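# Classification of irreducible Harish-Chandra modules over Lie algebras of Virasoro type

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Lie algebra is of Virasoro type if it contains the Virasoro algebra, is graded by $\operatorname{ad}d_0$ over a cyclic group, and is a sum of uniformly bounded Virasoro modules. The loop-Virasoro algebra, the Heisenberg–Virasoro and affine–Virasoro algebras, their map algebras, and $W_{1+\infty}$ are examples. We classify the irreducible Harish-Chandra modules over all such algebras. Up to a finite-dimensional tensor factor, they are highest weight modules, lowest weight modules, loop modules, and natural modules of general linear, orthogonal or symplectic Lie algebras of matrix differential operators.

As one step we prove the conjecture of Boyallian, Kac and Liberati on the infinite irreducible subalgebras of the general Lie conformal algebra $gc_n$.

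*AMS Subject Classification:* 17B10, 17B65, 17B68, 17B69.

## §1. Introduction

Mathieu [Ma] proved that an irreducible Harish-Chandra module over the Virasoro algebra is a highest weight module, a lowest weight module or a module of the intermediate series. Many Lie algebras of conformal field theory are obtained from the Virasoro algebra by adjoining tensor densities, and the same classification problem has been posed for each of them. This paper solves it for all of them at once.

All vector spaces are over $\mathbb C$. The **Virasoro algebra** $\mathrm{Vir}$ has basis $c,d_m$ ($m\in\mathbb Z$), with $c$ central and
$$[d_m,d_l]=(l-m)d_{m+l}+\delta_{m,-l}\frac{m^3-m}{12}c.$$
Fix a positive integer $k$ and put $\Gamma=\frac1k\mathbb Z$. A **Lie algebra of Virasoro type** is a Lie algebra $\mathcal L$ with a nonzero homomorphism $\mathrm{Vir}\to\mathcal L$, sending $c$ to a central element, such that

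* $\mathcal L=\bigoplus_{s\in\Gamma}\mathcal L_s$, where $\mathcal L_s=\{x\mid [d_0,x]=sx\}$;
* $\mathcal L$ is a sum of $\mathrm{Vir}$-submodules, each of which has uniformly bounded weight multiplicities.

Nothing is assumed about the other brackets, and the $\mathcal L_s$ may be infinite-dimensional. If $\mathcal L$ is of Virasoro type, so is $\mathcal L\otimes A$ for every commutative unital algebra $A$.

Earlier classifications treat one algebra or one family at a time. Guo, Lu and Zhao [GLZ] settled the loop-Virasoro and truncated Virasoro algebras, and Savage [Sa] the map Virasoro algebras. Other cases include the twisted Heisenberg–Virasoro algebra [LZ], the affine–Virasoro algebras [LPX], algebras of Weyl and Block type [Su1, Su2], and recently the loop mirror Heisenberg–Virasoro algebra [CDS]. For superconformal algebras see [MMZ]. These proofs use the multiplication table of the algebra in question.

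Without a multiplication table, one has to find all Lie algebras that can act irreducibly on a uniformly bounded module. This leads to the irreducible subalgebras of $gc_n$. The finite ones were found by D'Andrea and Kac [DK]. Boyallian, Kac and Liberati [BKL] conjectured that the infinite ones are of general linear, orthogonal or symplectic type. Partial results were obtained under an $sl_2$-invariance hypothesis [DSK] and in the presence of $sl_2$-currents [Z], and Kolesnikov [Ko] proved the associative analogue. To our knowledge the Lie conjecture has remained open.

The paper is arranged as follows. In Section 2 we construct local fields in $\mathcal L$ from the differentiator identity of Billig and Futorny [BF]. The idea that boundedness forces locality appears for superconformal algebras in [B]; see also [MMZ, CLY]. In Section 3 we show that an irreducible Harish-Chandra module is of highest weight, of lowest weight, or uniformly bounded (Theorem 3.1). The proof develops the dimension counts of [Ma] and [GLZ]. In Section 4 we obtain the uniformly bounded ones from modules that are free of finite rank over $\mathbb C[d_0]$ (Theorem 4.1), using the weighting functor of [N]. Section 5, which can be read on its own, proves the conjecture of [BKL] (Theorem 5.1). Section 6 gives the complete classification (Theorem 6.2) and a condition under which only loop modules occur (Corollary 6.3).

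## §2. Modules over Vir and local fields

A **weight module** is a module $X=\bigoplus_rX_r$ with $d_0=r$ on $X_r$. We always assume that the weights lie in finitely many cosets of $\mathbb Z$, which is automatic for irreducible $\mathcal L$-modules. It is a **Harish-Chandra module** if all $X_r$ are finite-dimensional, and **uniformly bounded** if their dimensions are bounded. Enveloping algebras are denoted by $\mathcal U(\cdot)$.

An irreducible Harish-Chandra $\mathcal L$-module whose weights are bounded above is a **highest weight module**. It is the irreducible quotient $L(U)$ of the module induced from a finite-dimensional irreducible $\mathcal L_0$-module $U$. Conversely, the PBW theorem applied to the stabilizer of $U$ shows that $L(U)$ is a Harish-Chandra module exactly when its subspaces $\mathcal L_{-s}U$ are all finite-dimensional (compare [KR]). **Lowest weight modules** are defined symmetrically.

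Let $V(\alpha,\beta)$ be the $\mathrm{Vir}$-module with basis $t^r$ ($r\in\alpha+\mathbb Z$), $c=0$ and $d_mt^r=(r+m\beta)t^{r+m}$. We use the following facts.

**(F1)** ([Ma]; see also [GLZ, §2].) An irreducible Harish-Chandra $\mathrm{Vir}$-module is a highest weight module, a lowest weight module or a subquotient of some $V(\alpha,\beta)$. Nontrivial irreducible highest and lowest weight modules are not uniformly bounded. In particular, if $c$ is a scalar on a nonzero uniformly bounded module, that scalar is $0$.

For a vector-valued function of several variables, the **shift** of a variable is the operator that increases it by $1$. Let $\Phi(s,u)$ be defined on a product of two cosets of $\mathbb Z$, and let $z,w$ be the shifts of $s,u$. We call $\Phi$ **local of order** $N$ if $(z-w)^N\Phi=0$. This means that for every $r$ the function $s\mapsto\Phi(s,r-s)$ is a polynomial of degree less than $N$.

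**(F2)** ([BF, Corollary 3.7].) Let $X$ be a uniformly bounded $\mathrm{Vir}$-module with $cX=0$. Then $(m,l)\mapsto d_md_l\in\operatorname{End}X$ is local, of an order depending only on the (finite) length of $X$.

**Lemma 2.1.** *Let $X$ be a Harish-Chandra $\mathrm{Vir}$-module on which $c$ is a scalar. If each vector is killed by $d_j$ for $j\gg0$, then the weights of $X$ are bounded above.*

*Proof.* By (F1), all irreducible subquotients are highest weight modules. If the lemma fails, they have infinitely many highest weights $h\ne0$ in some set $\lambda+\mathbb Z_{>0}$. For a highest weight vector $v$ of weight $h\neq 0$, the vector $d_jd_{-j}v$ vanishes for at most one $j>0$. So each of these subquotients has $\lambda$ or $\lambda-1$ as a weight. This contradicts $\dim(X_\lambda\oplus X_{\lambda-1})<\infty$. ∎

For a weight module $X$, the product $\bar X=\prod_rX_r$ is again a module. A **field** is an element $f=\sum_r f_r$ of $\bar X$ supported on one coset of $\mathbb Z$. A weight vector $v$ gives the field
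$$\hat v=\sum_{m\in\mathbb Z}d_mv.$$
If $v$ has weight $r$, then $\hat v_r=rv$. Let $F(X)$ be the span of the $\hat v$ with $v$ of nonzero weight.

**Lemma 2.2.** *Let $X$ be as in (F2), with order $N$. Then $F(X)$ is finite-dimensional. If $r\neq0$ and $J\subset r+\mathbb Z$ has $N$ elements, then $X_r=\sum_{u\in J}d_{r-u}X_u$.*

*Proof.* For $v\in X_r$, the field $\widehat{d_iv}=\sum_pd_{p-i}d_iv$ is a polynomial in $i$ of degree less than $N$, with value $r\hat v$ at $i=0$. By interpolation, $\hat v$ is a linear combination of fields $\hat w$ with $w\in X_u$, $u\in J$. Fixing one $J$ in each coset gives the first assertion. Taking components of weight $r$ gives the second. ∎

Let $\mathcal G$ be either $\mathcal L$ or $\mathcal L\ltimes V$, where $V$ is a uniformly bounded $\mathcal L$-module with $cV=0$. Two fields $a,b\in\bar{\mathcal G}$ are **local** if $(s,u)\mapsto[a_s,b_u]$ is local. Equivalently, $s\mapsto[a_s,b]\in\bar{\mathcal G}$ is a polynomial.

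**Lemma 2.3.** *Let $x,y\in\mathcal G$ be weight vectors, with $x$ of nonzero weight. Then $\hat x$ and $\hat y$ are local. If $d_md_l$ is local of order $N$ on all of $\mathcal G$, they are local of order $3N$.*

*Proof.* Write $d_mx$ for $[d_m,x]$, and put
$$\Phi(m,l,i)=[d_md_ix,\,d_ly],\qquad \Psi(m,l,i)=[d_ld_ix,\,d_my].$$
Let $z,w,\zeta$ be the shifts of $m,l,i$. By (F2), $(z-\zeta)^N\Phi=0$ and $(w-\zeta)^N\Psi=0$ for some $N$. For each fixed $i$, the function
$$\Phi+\Psi=d_md_l[d_ix,y]-[d_md_ld_ix,y]-[d_ix,d_md_ly]$$
is local in $(m,l)$, again by (F2). Choose polynomials $\pi_1,\pi_2$ with $(z-w)^{2N}=\pi_1(z-\zeta)^N+\pi_2(w-\zeta)^N$. Then
$$(z-w)^{2N}\Phi=\pi_2(w-\zeta)^N(\Phi+\Psi).$$
At $i=0$ the right side is a finite sum of local functions of $(m,l)$. Since $d_0x$ is a nonzero multiple of $x$, both assertions follow. ∎

The next statement is a form of Dong's lemma.

**Lemma 2.4.** *If $a,a',b$ are pairwise local fields, then each field $[a_s,a']$ is local with $b$.*

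*Proof.* Let $z_1,z_2,z_3$ be the shifts of $s,u,r$. The function $[[a_s,a'_u],b_r]$ is killed by a power of $z_1-z_2$. By the Jacobi identity it is also killed by a power of $(z_1-z_3)(z_2-z_3)$. The Nullstellensatz shows that a power of $z_2-z_3$ kills it. ∎

**Corollary 2.5.** *If $B\subset\mathcal L$ is a uniformly bounded $\mathrm{Vir}$-submodule, so is $[B,B]$.*

*Proof.* By Lemmas 2.2 and 2.3, there are fields $a^1,\dots,a^p$, pairwise local of some order $N$, whose components span every $B_s$ with $s\ne0$. For fixed $r$, the elements $[a^i_s,a^j_{r-s}]$ span a space of dimension at most $p^2N$. Together with $[B_0,B_r]$ they span $[B,B]_r$. ∎

## §3. Rough classification of Harish-Chandra modules over $\mathcal L$

**Theorem 3.1.** *An irreducible Harish-Chandra module $V$ over a Lie algebra of Virasoro type is a highest weight module, a lowest weight module or a uniformly bounded module.*

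*Proof.* The element $c$ acts as a scalar. Suppose that $V$ is not uniformly bounded. After applying the automorphism $d_m\mapsto-d_{-m}$, $c\mapsto-c$ if necessary, we may assume that $\dim V_{\mu-n}$ is unbounded as $n\to+\infty$, for some $\mu$. Choose $n>0$ with $\mu-n\ne0$ and $\dim V_{\mu-n}>\dim V_\mu+\dim V_{\mu+1}$. Some nonzero $v\in V_{\mu-n}$ is then killed by $d_n$ and $d_{n+1}$, hence by $d_j$ for all $j\gg0$. By Lemma 2.1, the module $X=\mathcal U(\mathrm{Vir})v$ has a largest weight $\lambda$.

**Claim.** If $B\subset\mathcal L$ is a uniformly bounded $\mathrm{Vir}$-submodule, then $B_sv=0$ for $s\gg0$.

The set $X^B=\{w\in X\mid B_sw=0\text{ for }s\gg0\}$ is a $\mathrm{Vir}$-submodule. Let $N$ be the order given by (F2) for $B$, and let $p$ be a positive integer. Consider the vectors $w\in X_{\lambda-p}$ such that
$$B_uw=0\quad\text{for all }u\in\Gamma,\ p\le u<p+N.\tag{3.1}$$
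They form a subspace of codimension at most
$$\Big(\max_u\dim B_u\Big)\sum_{u\in\Gamma,\ 0\le u<N}\dim V_{\lambda+u},$$
which does not depend on $p$. Such a $w$ is also killed by $d_j$ for $j>p$. For $s\ge2p+N$, Lemma 2.2 gives $B_s=\sum_u[d_{s-u},B_u]$, where $u\in s+\mathbb Z$ runs over the range in (3.1). Hence $w\in X^B$.

So $X/X^B$ is uniformly bounded, and its weights are bounded above. By (F1) its irreducible subquotients are trivial, so it has no nonzero weight. Thus $v\in X^B$, proving the Claim.

Let $V^+$ be the set of all vectors with the property in the Claim. Let $w\in V^+$, let $x\in\mathcal L_u$, and enlarge $B$ so that $x\in B$. Then
$$B_sxw\subset xB_sw+[B,B]_{s+u}w,$$
which vanishes for $s\gg0$ by Corollary 2.5. Therefore $V^+$ is a nonzero submodule, and $V^+=V$. Taking for $B$ the image of $\mathrm{Vir}$ and applying Lemma 2.1, we see that $V$ is a highest weight module. ∎

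Let $\mathcal L'$ be the subalgebra generated by the $\mathcal L_s$ with $s\neq0$. It is an ideal, it is of Virasoro type, and $\mathcal L=\mathcal L'+\mathcal L_0$. We call $\mathcal L$ **reduced** if $\mathcal L=\mathcal L'$. A standard argument of Clifford theory reduces our problem to this case.

**Proposition 3.2.** *Every irreducible Harish-Chandra $\mathcal L$-module $V$ has the form $V'\otimes U$, where $V'$ is an $\mathcal L$-module that is irreducible over $\mathcal L'$, and $U$ is a finite-dimensional irreducible $\mathcal L/\mathcal L'$-module.*

*Proof.* Fix $r$ with $V_r\ne0$, and let $A$ be the image of $\mathcal U(\mathcal L')_0$ in $\operatorname{End}V_r$. Then $\mathcal L_0$ normalizes $A$, and together they act irreducibly on $V_r$. Derivations preserve the radical of $A$, so the radical is zero and $V_r$ is a direct sum of irreducible $A$-modules $Y_i$.

The largest $\mathcal L'$-submodule of $V$ that does not have $r$ as a weight is stable under $\mathcal L_0$, hence zero. It follows that each $\mathcal U(\mathcal L')Y_i$ is irreducible. Their sum is $\mathcal L$-stable, so it equals $V$.

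Now $\mathcal L/\mathcal L'$ acts by derivations on the finite-dimensional semisimple algebra $\operatorname{End}_{\mathcal L'}V$. Derivations kill central idempotents, so this algebra is a matrix algebra $\operatorname{End}U$, and $V=V'\otimes U$. The action by derivations is given by a homomorphism $\rho:\mathcal L/\mathcal L'\to sl(U)$. The operators $x-1\otimes\rho(x)$ commute with $\operatorname{End}U$ and define the action on $V'$. ∎

By Schur's lemma, the action of $\mathcal L$ on $V'$ is determined by that of $\mathcal L'$ up to a character of $\mathcal L/\mathcal L'$. **From now on $\mathcal L$ is reduced.**

## §4. Uniformly bounded modules

A **polynomial module** is an $\mathcal L$-module $E$ that is free of finite rank over $\mathbb C[d_0]$, and in which $m\mapsto d_mf$ is a polynomial for every $f\in E$. For $\alpha\in\mathbb C$ put
$$W(E,\alpha)=\bigoplus_{r\in\alpha+\Gamma}E/(d_0-r)E.$$
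Write $f[r]$ for the class of $f$ in the summand indexed by $r$. The rule $x\cdot f[r]=(xf)[r+s]$, for $x\in\mathcal L_s$, makes $W(E,\alpha)$ a uniformly bounded $\mathcal L$-module. Let $W'(E,\alpha)$ be its quotient by the subspace of $\mathcal L$-invariant vectors. That subspace has weight $0$, so $W'=W$ when $\alpha\notin\Gamma$.

Every nonzero polynomial module contains an irreducible one. Indeed, let $E_1$ be a nonzero submodule of minimal rank. Its quotient by any nonzero submodule is finite-dimensional, so it is killed by $\mathrm{Vir}$ and hence by $\mathcal L$. Therefore $\mathcal LE_1\ne0$ lies in every nonzero submodule of $E_1$, and is irreducible.

Let $\mathcal R\subset\bar{\mathcal L}$ be the $\mathcal L$-submodule generated by $F(\mathcal L)$. It is spanned by the fields $[x_1,[\dots,[x_p,\hat x]\dots]]$, with $x$ and the $x_i$ of nonzero weight. They are pairwise local by Lemmas 2.3 and 2.4, because $x_i$ is a multiple of a component of $\hat x_i$. Their components span $\mathcal L$. Also, $\mathcal R$ contains
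$$\mathbf d=\sum_md_m=\tfrac14\big(\hat d_1-\hat d_{-1}\big).$$

**Theorem 4.1.** *Every nontrivial irreducible uniformly bounded $\mathcal L$-module $V$ is a quotient of $W(E,\alpha)$ for some irreducible polynomial module $E$ and some $\alpha$.*

*Proof.* We have $cV=0$ by (F1), and $F(V)\neq0$ because $V$ has a nonzero weight. Let $M=M(V)\subset\bar V$ be the submodule generated by $F(V)$. Lemmas 2.3 and 2.4, applied in $\mathcal L\ltimes V$, show that $M$ is spanned by fields that are local with every field in $\mathcal R$.

**Claim 1.** $M$ is torsion-free over $\mathbb C[d_0]$.

An eigenvector $f\in M$ of $d_0$ lies in some $V_r$. For a field $a\in\mathcal R$, the function $s\mapsto a_sf$ is a polynomial, and each of its components vanishes for all but one $s$. So it is zero. Hence $\mathcal Lf=0$, which is impossible.

**Claim 2.** $d_0M\subset\mathbb C[d_0]F(V)$.

Let $f\in M$ be a field. It is local with $\mathbf d$, so $d_mf=\sum_im^ig_i$ with $g_i\in M$. Since $d_{r-s}f_s=(d_{r-s}f)_r$, we get
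$$\widehat{f_s}=\sum_i(d_0-s)^ig_i.\tag{4.1}$$
Write the right side as $\sum_js^jh_j$. It lies in $F(V)$ for infinitely many $s$, so all $h_j$ lie in $F(V)$. Substituting $d_0$ for $s$ gives $\sum_jd_0^jh_j=g_0=d_0f$. Claim 2 follows.

By the two claims and Lemma 2.2, the $\mathbb C[d_0]$-module $M\cong d_0M$ is free of finite rank. Thus $M$ is a polynomial module. Take an irreducible submodule $E$ of $M$ and a weight $\alpha$ of $V$. Then $f[r]\mapsto f_r$ is a nonzero homomorphism $W(E,\alpha)\to V$. ∎

Let $\sigma$ be the automorphism of $\mathcal L$ that acts as $e^{2\pi\sqrt{-1}\,s}$ on $\mathcal L_s$. The **twists** of a module are its pullbacks by $1,\sigma,\dots,\sigma^{k-1}$.

**Proposition 4.2.** *Let $E$ be an irreducible polynomial module. Then $W'(E,\alpha)$ is a direct sum of at most $k$ nontrivial irreducible modules. Each summand determines $\alpha+\Gamma$, and determines $E$ up to isomorphism and twisting.*

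*Proof.* Put $W=W(E,\alpha)$. Let $\tilde E\subset\bar W$ be the span of the fields $\sum_{r\in\gamma}f[r]$, where $f\in E$ and $\gamma$ is one of the $k$ cosets of $\mathbb Z$ in $\alpha+\Gamma$. This module is graded by the cosets. It is also the direct sum of the $k$ twists of $E$, which are embedded by
$$f\mapsto\sum_re^{2\pi\sqrt{-1}\,j(r-\alpha)}f[r],\qquad 0\le j<k.$$
A graded submodule of $\tilde E$ has a graded complement, as one sees by taking the degree zero part of a projection onto it. So $\tilde E$ is a direct sum of at most $k$ graded-irreducible modules $\tilde E_i$. Correspondingly $W=\bigoplus_iW_i$, where $W_i$ is spanned by the components of the elements of $\tilde E_i$.

Let $X\subset W_i$ be a submodule containing a vector $v\ne0$ of nonzero weight. By the computation (4.1), $\hat v\in\tilde E_i$. The elements of $\tilde E_i$ with all components in $X$ therefore form a nonzero graded submodule, and $X=W_i$. Thus proper submodules of $W_i$ have weight $0$ and consist of invariant vectors. This proves the first assertion.

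Let $V$ be the irreducible quotient of $W_i$. The natural map $\tilde E_i\to\bar V$ is injective with image $M(V)$, by graded irreducibility and (4.1). So $M(V)$ is a direct sum of twists of $E$. Finally, $\alpha+\Gamma$ is determined by any weight of $V$. ∎

**Remark.** Theorem 3.1, Theorem 4.1 and Proposition 4.2 also hold for Lie superalgebras with $\mathrm{Vir}$ in the even part. The proofs change only by signs in the Jacobi identity. The remaining sections concern Lie algebras only.

## §5. Irreducible subalgebras of $gc_n$

Let $T^s$ act on $\mathbb C[D]^n$ by $T^sf(D)=f(D-s)$, for $s\in\mathbb C$. Put $\mathcal C=\operatorname{Mat}_n(\mathbb C[x,y])$. We identify $b\in\mathcal C$ with the family of operators
$$b(s)=b(D,D-s)\,T^s,\qquad s\in\mathbb C.$$
Multiplying the family by $s$ corresponds to multiplying the matrix by $x-y$, so we write $s=x-y$. An operator $u(\lambda)$ acts on families from the left by $b\mapsto(s\mapsto u(\lambda)b(s-\lambda))$, and similarly from the right. In terms of matrices,
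$$u(\lambda)\cdot b=u(x,x-\lambda)\,b(x-\lambda,y),\qquad b\cdot u(\lambda)=b(x,y+\lambda)\,u(y+\lambda,y).\tag{5.1}$$

A $\mathbb C[s]$-submodule of $\mathcal C$ is an **associative subalgebra** if it is closed under all products $u(\lambda)\cdot b$. It is a **Lie subalgebra** if it is closed under all brackets $u(\lambda)\cdot b-b\cdot u(\lambda)$. With $\partial=-s$, these are the conformal subalgebras of $\mathrm{Cend}_n$ and of $gc_n$, respectively. A subalgebra is **finite** if it has finite rank over $\mathbb C[s]$. It is **irreducible** if its operators preserve no nonzero proper $\mathbb C[D]$-submodule of $\mathbb C[D]^n$. We need two known results.

**(F3)** (The conformal Cartan–Jacobson theorem of [DK], together with [CK].) For a finite irreducible Lie subalgebra there is a $\mathbb C[D]$-basis of $\mathbb C[D]^n$ in which every element has the form $T^s(p(s)D+C(s))$, with $p\in\mathbb C[s]$ and $C\in\operatorname{Mat}_n(\mathbb C[s])$.

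**(F4)** ([Ko].) An infinite irreducible associative subalgebra equals $\mathcal C\,Q(y)$ for a polynomial matrix $Q$ with $\det Q\ne0$.

Given $\kappa\in\mathbb C$, put $b^\dagger(x,y)=b(\kappa-y,\kappa-x)^{\mathsf T}$. For a matrix $P$ in one variable, put $P^\dagger(x)=P(\kappa-x)^{\mathsf T}$. On operators, $\dagger$ is the anti-involution that transposes matrices, fixes $T^s$ and sends $D$ to $\kappa-D$. The **classical subalgebras** are the following, where $P$ is a polynomial matrix with $\det P\ne0$:
$$\begin{aligned}
gc_{n,P}&=\mathcal C\,P(y),\\
oc_{n,P}&=\{XP(y)\mid X\in\mathcal C,\ X^\dagger=-X\}&&\text{if }P^\dagger=P,\\
spc_{n,P}&=\{XP(y)\mid X\in\mathcal C,\ X^\dagger=X\}&&\text{if }P^\dagger=-P.
\end{aligned}$$
A simultaneous translation of $x$ and $y$ makes $\kappa=0$, which gives the list conjectured in [BKL].

**Theorem 5.1.** *The infinite irreducible Lie subalgebras of $gc_n$ are exactly the classical subalgebras.*

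*Proof.* A classical subalgebra is clearly infinite. Let $f\ne0$ lie in an invariant submodule, and fix $x_0\in\mathbb C$. Choose $y_0$ with $P(y_0)f(y_0)\neq0$ and $x_0+y_0\ne\kappa$. In all three cases $X(x_0,y_0)$ can be any matrix. So the submodule maps onto $\mathbb C^n$ under evaluation at every $x_0$, and it must be all of $\mathbb C[D]^n$.

Conversely, let $R$ be an infinite irreducible Lie subalgebra. Let $\mathcal P\subset\mathcal C\times\mathcal C$ be the span of the pairs $(u,u')$ given by
$$u(s)=a_1(s_1)\cdots a_p(s_p),\qquad u'(s)=(-1)^pa_p(s_p)\cdots a_1(s_1),\tag{5.2}$$
where $p\ge1$, $a_i\in R$, and the $s_i$ are polynomials in $s$ with sum $s$.

The pairs with $s_1,\dots,s_{p-1}$ constant already span $\mathcal P$. Indeed, their span is a $\mathbb C[s]$-module because $R$ is one, and (5.2) is a polynomial in $s_1,\dots,s_{p-1}$ with coefficients in that span.

The space $\mathcal P$ is stable under exchange of the two entries. If it contains $(u,u')$ and $(v,v')$, then it contains
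$$\big(u(\lambda)\cdot v,\ v'\cdot u'(\lambda)\big)\quad\text{and}\quad\big(v\cdot u(\lambda),\ u'(\lambda)\cdot v'\big).\tag{5.3}$$
Both projections of $\mathcal P$ are therefore the same associative subalgebra $A\supset R$. By (F4), $A=\mathcal C\,Q(y)$.

The main point is that $R$ is stable under certain two-sided multiplications by elements of $A$.

**Claim 1.** Let $(u,u'),(v,v')\in\mathcal P$, and let $z,w$ be the shifts of $\lambda,\mu$. There is an integer $K$ such that, for all $b\in R$ and $\lambda,\mu\in\mathbb C$,
$$(z-w)^K\big(u(\lambda)\cdot b\cdot v'(\mu)+v(\mu)\cdot b\cdot u'(\lambda)\big)\in R.\tag{5.4}$$

By bilinearity we may take $(u,u')$ as in (5.2), and $(v,v')$ built in the same way from $a'_1(r_1),\dots,a'_q(r_q)$, with all parameters except $s_p,r_q$ constant. For the moment regard the $s_i,r_j$ as independent variables, with shifts $z_i,w_j$. The function
$$G=\operatorname{ad}a_1(s_1)\cdots\operatorname{ad}a_p(s_p)\,\operatorname{ad}a'_1(r_1)\cdots\operatorname{ad}a'_q(r_q)\,b$$
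takes values in $R$. It expands into $2^{p+q}$ terms, according to which factors stand to the left of $b$.

A product of some of the factors is a polynomial in $D$ and their parameters, times $T$ raised to the sum of those parameters. So it is killed by the $K_0$-th power of the difference of any two of the corresponding shifts. Here $K_0$ depends only on the $a_i$ and $a'_j$. Hence $\Pi=\prod_{i,j}(z_i-w_j)^{K_0}$ kills every term in which some $a_i$ and some $a'_j$ stand on the same side of $b$.

Only two terms are not of this kind, and their sum is $H=u\cdot b\cdot v'+v\cdot b\cdot u'$. Thus $\Pi H=\Pi G$ takes values in $R$. Moreover $H$ is killed by all $(z_i-z_p)^{K_0}$ and $(w_j-w_q)^{K_0}$. By the Nullstellensatz, the ideal generated by these polynomials and $\Pi$ contains some $(z_p-w_q)^K$. The exponent does not depend on $b$, and Claim 1 follows.

**Claim 2.** Fix $K$. The elements
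$$Z=(z-w)^K\big(u(\lambda)\cdot b\cdot v'(\mu)\big),\qquad u=CQ(y),\quad v'=C'Q(y),\tag{5.5}$$
with $b\in R$, $\lambda,\mu\in\mathbb C$ and $C,C'$ matrix units, span $A$ over $\mathbb C[s]$.

Put $Y=Q(x)b(x,y)$ and $(\Delta Y)(x,y)=Y(x-1,y)-Y(x,y+1)$. By (5.1),
$$Z=C\,(\Delta^KY)(x-\lambda,y+\mu)\,C'\,Q(y).\tag{5.6}$$
So the span is $\operatorname{Mat}_n(S)Q(y)$, where $S\subset\mathbb C[x,y]=\mathbb C[s,y]$ is the $\mathbb C[s]$-span of all translates of the entries of the matrices $\Delta^KY$.

Use $s,y$ as coordinates. The matrices $Y$ form a $\mathbb C[s]$-module of infinite rank, so their degrees in $y$ are unbounded. The operator $\Delta$ lowers a positive degree by exactly one. Hence $S$ has elements of arbitrarily large degree. Being translation invariant, $S$ is stable under $\partial/\partial s$ and $\partial/\partial y$. For each $j$, the coefficients of $y^j$ in its elements of degree at most $j$ therefore form a nonzero ideal of $\mathbb C[s]$ that is stable under $\partial/\partial s$. This ideal is $\mathbb C[s]$. By induction on $j$ we get $S=\mathbb C[s,y]$, proving Claim 2.

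**Claim 3.** A nonzero $\mathbb C[s]$-submodule $I\subset A$ that is stable under both operations (5.1), for all $u\in A$, equals $A$.

Apply (5.6) with $K=0$ to a nonzero $b\in I$. The translates of a nonzero polynomial span a space containing $1$, so $Q(y)\in I$. Then $X(x)Q(x-\lambda)Q(y)\in I$ for all polynomial matrices $X$ and all $\lambda$. The polynomials $\det Q(x-\lambda)$ have no common zero, so $\operatorname{Mat}_n(\mathbb C[x])Q(y)\subset I$. Multiplying by $\mathbb C[s]$ gives Claim 3.

By (5.3) and Claim 3, the space $I=\{u\mid(u,0)\in\mathcal P\}$ is either $A$ or $0$.

**Case 1.** $I=A$.

Then $\mathcal P=A\times A$. Apply Claim 1 to the finitely many pairs $(u,0)$ and $(0,v')$ with $u,v'$ as in (5.5). For large $K$, all the elements $Z$ lie in $R$. By Claim 2, $R=A=gc_{n,Q}$.

**Case 2.** $I=0$.

Then $\mathcal P$ is the graph of a $\mathbb C[s]$-linear involution $*$ of $A$. It satisfies
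$$(u(\lambda)\cdot b)^*=b^*\cdot u^*(\lambda),\qquad (b\cdot u(\lambda))^*=u^*(\lambda)\cdot b^*,$$
and $b^*=-b$ for $b\in R$. For the pairs $(u,u^*)$ and $(v'^*,v')$, the element (5.4) is $Z-Z^*$. Claim 2 now gives
$$R=\{b\in A\mid b^*=-b\}.$$

It remains to determine $*$. Such anti-involutions are described in [BKL], and we include a proof. Let $\mathbf x,\mathbf y$ be the operators of multiplication by $x,y$ on $A$. If $\ell$ and $\rho$ denote the left and right operations in (5.1), then
$$[\mathbf x,\ell]=\lambda\ell,\qquad[\mathbf y,\rho]=-\lambda\rho,\qquad[\mathbf x,\rho]=[\mathbf y,\ell]=0.$$
So $*\mathbf x*+\mathbf y$ commutes with all $\ell$ and $\rho$, and with $s$. Since $A$ has countable dimension, Claim 3 and Schur's lemma show that this operator is a scalar $\kappa$. Define $\dagger$ using this $\kappa$. Then $\theta(b)=(b^*)^\dagger$ is a $\mathbb C[x,y]$-linear bijection from $A$ onto $Q^\dagger(x)\mathcal C$ that preserves products.

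For $x,y$ outside a finite set, $\theta$ specializes to linear automorphisms $\theta_{x,y}$ of $\operatorname{Mat}_n(\mathbb C)$. By (5.1) they satisfy
$$\theta_{x,y}(CC')=\theta_{x,o}(C)\,\theta_{o,y}(C')$$
whenever $o$ is also outside that set. Fix $o$. The algebra automorphism $\theta_{o,o}$ is conjugation by some matrix $J_0$. With $J(x)=\theta_{x,o}(1)J_0$, we obtain $\theta_{x,y}(C)=J(x)CJ(y)^{-1}$. Thus
$$b^*=P(x)^{-1}\,b^\dagger\,P(y),\qquad P=J^\dagger.$$

The equation $b^{**}=b$ forces $P^\dagger=\eta P$ with $\eta=\pm1$. The equation $A^*=A$ reads
$$(P^{-1}Q^\dagger)(x)\ \mathcal C\ (PQ^{-1})(y)=\mathcal C.$$
As $x$ and $y$ are independent, $PQ^{-1}$ and its inverse are polynomial matrices. Hence $A=\mathcal C\,P(y)$ and $(XP(y))^*=\eta X^\dagger P(y)$. Therefore $R=oc_{n,P}$ or $R=spc_{n,P}$. ∎

## §6. Complete classification of Harish-Chandra modules over $\mathcal L$

Let $E=\mathbb C[D]^n$ be a polynomial module, with $D=d_0$. An element of $\mathcal L_s$ acts on $E$ as $B(D)T^s$ for some polynomial matrix $B$. On $W(E,\alpha)=\bigoplus_r\mathbb C^n\otimes t^r$ it acts as the differential operator $B(t\frac d{dt})\,t^s$.

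For a field $a\in\mathcal R$ and $f\in E$, the function $s\mapsto a_sf$ is a polynomial. This is clear for $a=\hat x$, whose components are $[d_m,x]$, and the property is preserved by the action of $\mathcal L$ on fields. So $a$ defines an element of $\mathcal C$. Let $R(E)$ be the span of these elements. It is a Lie subalgebra of $gc_n$, since closure under the bracket holds for $\lambda$ in a coset of $\mathbb Z$ and hence for all $\lambda$. The components of $\mathcal R$ span $\mathcal L$, so $R(E)$ is irreducible if and only if $E$ is.

We call $E$ **classical** if $R(E)$ is a classical subalgebra, and we then call $W'(E,\alpha)$ a **natural module**. When $k=1$, the image of $\mathcal L$ is then the Lie algebra of all operators $X\,P(t\frac d{dt})$, where $X$ runs over all, all skew-adjoint, or all self-adjoint $n\times n$ differential operators with Laurent polynomial coefficients.

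An **anchor** of $\mathcal L$ is a linear map $\varepsilon:\mathcal L\to\mathbb C$ such that $\varepsilon(d_m)=1$ for all $m$ and
$$\varepsilon([x,y])=(u-s)\,\varepsilon(x)\varepsilon(y),\qquad x\in\mathcal L_s,\ y\in\mathcal L_u.\tag{6.1}$$
Condition (6.1) says that $x\mapsto\varepsilon(x)t^{s+1}\frac d{dt}$ is a homomorphism. The kernel $\mathcal L^\varepsilon$ of $\varepsilon$ is a subalgebra of codimension one, the isotropy algebra of the point $t=1$. It has the character $\chi(x)=\varepsilon([d_0,x])$.

Let $(\varphi,U)$ be a finite-dimensional representation of $\mathcal L^\varepsilon$, and extend $\varphi$ linearly to $\mathcal L$ by $\varphi(d_0)=0$. The representation property is equivalent to
$$\varphi([x,y])=[\varphi(x),\varphi(y)]+\varepsilon(x)\varphi([d_0,y])-\varepsilon(y)\varphi([d_0,x]),\qquad x,y\in\mathcal L.\tag{6.2}$$
Equations (6.1) and (6.2) say precisely that
$$x\mapsto T^s\big(\varepsilon(x)D+\varphi(x)\big),\qquad x\in\mathcal L_s,\tag{6.3}$$
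defines an $\mathcal L$-module $E(\varepsilon,U)=\mathbb C[D]\otimes U$. The action on $W(E(\varepsilon,U),\alpha)$ is
$$x(v\otimes t^r)=\big(r\varepsilon(x)+\varphi(x)\big)v\otimes t^{r+s}.\tag{6.4}$$
We call $W'(E(\varepsilon,U),\alpha)$ a **loop module**. For irreducible $U$, it differs from (6.4) only when $U$ is trivial and $\alpha\in\Gamma$.

**Proposition 6.1.** *The irreducible polynomial modules $E$ with $R(E)$ finite are exactly the $E(\varepsilon,U)$, where $\varepsilon$ is an anchor and $U\not\cong\chi$ is a finite-dimensional irreducible $\mathcal L^\varepsilon$-module. The module $E(\varepsilon,U)$ determines $\varepsilon$ and the isomorphism class of $U$.*

*Proof.* Let $E$ be irreducible with $R(E)$ finite. By (F3), the action has the form (6.3), with $\varepsilon(d_0)=1$ and $\varphi(d_0)=0$. As $c$ is a scalar, $\varepsilon(c)=0$. So the polynomial $p(m)=\varepsilon(d_m)$ satisfies $p(m)p(-m)=1$, and $p=1$. Thus $\varepsilon$ is an anchor and $E=E(\varepsilon,U)$. Clearly $U$ is irreducible. If $U\cong\chi$, then $x$ acts as $\varepsilon(x)DT^s$, and $DE$ is a proper submodule, which is impossible.

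Conversely, let $U\not\cong\chi$ be irreducible, and put $E=E(\varepsilon,U)$ and $\varphi_m=\varphi(d_m)$. By (6.1), $\varepsilon(c)=0$, so $c$ is a scalar on the module (6.4). By (F1) and (F2), the function $(r+l+\varphi_m)(r+\varphi_l)$ is local in $(m,l)$, of some even order $N\geq2$ independent of $r$. Taking the coefficient of $r$ gives $\psi(m)+\psi(l)=0$ for all $m,l$, where $\psi$ is the $N$-th difference of $m\mapsto\varphi_m$. Hence $\varphi_m$ is a polynomial in $m$. So $E$ is a polynomial module, and $R(E)$ is finite by (6.3).

Take an irreducible submodule $E'\subset E$. By the first part, $E'\cong E(\varepsilon',U')$ with $U'$ irreducible. The inclusion is given by a matrix $G(D)=G_jD^j+\cdots+G_0$, with $G_j\ne0$, such that
$$(\varepsilon(x)D+\varphi(x))\,G(D)=G(D+s)\,(\varepsilon'(x)D+\varphi'(x)),\qquad x\in\mathcal L_s.$$
The two highest coefficients give $\varepsilon=\varepsilon'$ and $\varphi(x)G_j=G_j(\varphi'(x)+j\chi(x))$. By Schur's lemma $G_j$ is invertible. So $E/E'$ is finite-dimensional, and $\mathcal LE\subset E'$.

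The image of $\mathcal LE$ in $E/DE=U$ is $\sum_x(\varphi(x)-\chi(x))U$, which equals $U$. Since $DE\subset\mathcal LE$, we get $E'=E$. Finally, any isomorphism $E(\varepsilon',U')\to E(\varepsilon,U)$ is given by such a matrix $G$ with constant determinant. This forces $j=0$ and $U'\cong U$. ∎

Theorem 3.1, Theorem 4.1, Proposition 4.2, Theorem 5.1 and Proposition 6.1 together give our main result.

**Theorem 6.2.** *Let $\mathcal L$ be a reduced Lie algebra of Virasoro type.*

*(a) Every irreducible Harish-Chandra $\mathcal L$-module is one of the following:*

1. *a highest weight module or a lowest weight module;*
2. *a direct summand of a loop module $W'(E(\varepsilon,U),\alpha)$, where $\varepsilon$ is an anchor and $U\not\cong\chi$ is a finite-dimensional irreducible $\mathcal L^\varepsilon$-module;*
3. *a direct summand of a natural module $W'(E,\alpha)$, where $E$ is classical.*

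*(b) Each module $W'(E,\alpha)$ in 2 and 3 is a direct sum of at most $k$ nontrivial irreducible uniformly bounded modules. Each summand determines $\alpha+\Gamma$, and determines $E$ up to isomorphism and twisting.*

*(c) If $k=1$, the nontrivial irreducible uniformly bounded modules are classified by the triples $(\varepsilon,U,\alpha+\mathbb Z)$ in 2 together with the pairs $(E,\alpha+\mathbb Z)$ in 3, where $U$ and $E$ are taken up to isomorphism.*

Proposition 3.2 extends this to algebras that are not reduced. Natural modules do occur, for instance for $W_{1+\infty}$. The next result shows that they require arbitrarily long $\mathrm{Vir}$-modules inside $\mathcal L$.

**Corollary 6.3.** *Suppose that $\mathcal L$ is a sum of uniformly bounded $\mathrm{Vir}$-submodules of bounded length. Then every irreducible Harish-Chandra $\mathcal L$-module is a highest weight module, a lowest weight module or a direct summand of a loop module.*

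*Proof.* For fields $a,b\in\mathcal R$, write $a\sim b$ if $\operatorname{ad}a_s\operatorname{ad}b_u$ is local as a function with values in $\operatorname{End}\mathcal L$. This relation is symmetric, because $[a_s,b_u]$ is local. If $a\sim b$ and $a'\sim b$, then $[a_s,a']\sim b$, by the argument of Lemma 2.4.

By (F2), $d_md_l$ is local on all of $\mathcal L$. The uniform bound in Lemma 2.3 gives $\hat x\sim\mathbf d$ for every $x$ of nonzero weight. Hence $a\sim\mathbf d$ for all fields $a\in\mathcal R$. For any field $b\in\mathcal R$, the operator identity
$$[d_m,x]\,b_u=d_m[x,b_u]+d_mb_u\,x-x\,d_mb_u$$
now shows that $\hat x\sim b$. Therefore $a\sim b$ for all fields $a,b\in\mathcal R$.

Suppose that $E$ is classical, and run the proof of Theorem 5.1 for $R=R(E)$. The locality just proved passes to $R$, and it extends to all complex parameters by polynomiality. So in Claim 1 we have $\Pi G=0$ for a large $K_0$ independent of $b$. The elements (5.4) are then zero for large $K$. But in both cases of that proof they span $R$ over $\mathbb C[s]$, a contradiction. ∎

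The hypothesis holds for every uniformly bounded $\mathcal L$, and for all its map algebras $\mathcal L\otimes A$. We end with two examples.

**Example 1.** In Corollary 6.3, let $\mathcal L=\mathrm{Vir}+\mathfrak n$ with $\mathfrak n$ a solvable ideal. This covers the truncated Virasoro, Heisenberg–Virasoro and Schrödinger–Virasoro algebras. Consider a loop module with $U$ irreducible.

The anchor vanishes on $\mathfrak n$. Otherwise, by (6.1), it would be nonzero in infinitely many degrees on every term of the derived series of $\mathfrak n$. Since $\varphi(d_m)$ is a polynomial in $m$, the map $\varphi$ kills the vector fields that vanish to high order at $t=1$. So $\varphi(\mathcal L^\varepsilon)$ is solvable, and $\dim U=1$. Thus every irreducible uniformly bounded module has weight spaces of dimension at most one.

**Example 2.** Let $\mathcal L=\mathrm{Vir}\otimes A$, and let $E(\varepsilon,U)$ be irreducible. The element $d_1\otimes a$ generates the ideal $\mathrm{Vir}\otimes aA$. So the $a$ for which $d_1\otimes a$ acts as zero form an ideal, of finite codimension by (6.3). We may therefore assume that $A$ is a finite product of finite-dimensional local algebras.

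By (6.1), $\varepsilon$ is nonzero on only one factor. The other factors act trivially, because $\mathrm{Vir}$ has no nontrivial finite-dimensional module. So we may take $A$ local, and Example 1 gives $\dim U=1$. For $a$ in the maximal ideal, (6.2) with $x=d_1$ and $y=d_0\otimes a$ gives $\varphi(d_1\otimes a)=0$. The loop modules are thus the evaluation modules of the intermediate series, as found in [GLZ] and [Sa].

## References

[B] Y. Billig, Towards Kac–van de Leur conjecture: locality of superconformal algebras, arXiv:2006.02404.

[BF] Y. Billig and V. Futorny, Classification of irreducible representations of Lie algebra of vector fields on a torus, *J. Reine Angew. Math.* 720 (2016), 199–216.

[BKL] C. Boyallian, V. G. Kac and J. I. Liberati, On the classification of subalgebras of $\mathrm{Cend}_N$ and $gc_N$, *J. Algebra* 260 (2003), 32–63.

[CDS] H. Chen, X. Dai and Y. Su, Classification of simple Harish-Chandra modules over the loop mirror Heisenberg–Virasoro algebra, arXiv:2608.30187.

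[CK] S.-J. Cheng and V. G. Kac, Conformal modules, *Asian J. Math.* 1 (1997), 181–193.

[CLY] H. Chen, M. Liu and Y. Yang, Finite conformal models and the Kac–van de Leur conjecture, arXiv:2611.29212.

[DK] A. D'Andrea and V. G. Kac, Structure theory of finite conformal algebras, *Selecta Math.* 4 (1998), 377–418.

[DSK] A. De Sole and V. G. Kac, Subalgebras of $gc_N$ and Jacobi polynomials, *Canad. Math. Bull.* 45 (2002), 567–605.

[GLZ] X. Guo, R. Lu and K. Zhao, Classification of irreducible Harish-Chandra modules over the loop-Virasoro algebra, arXiv:0801.4217.

[Ko] P. S. Kolesnikov, Associative conformal algebras with finite faithful representation, *Adv. Math.* 202 (2006), 602–637.

[KR] V. G. Kac and A. Radul, Quasifinite highest weight modules over the Lie algebra of differential operators on the circle, *Comm. Math. Phys.* 157 (1993), 429–457.

[LPX] D. Liu, Y. Pei and L. Xia, Classification of quasi-finite irreducible modules over affine Virasoro algebras, *J. Lie Theory* 31 (2021).

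[LZ] R. Lu and K. Zhao, Classification of irreducible weight modules over the twisted Heisenberg–Virasoro algebra, *Commun. Contemp. Math.* 12 (2010), 183–205.

[Ma] O. Mathieu, Classification of Harish-Chandra modules over the Virasoro Lie algebra, *Invent. Math.* 107 (1992), 225–234.

[MMZ] C. Martínez, O. Mathieu and E. Zelmanov, Cuspidal modules over superconformal algebras of rank $\ge1$, arXiv:2505.20974.

[N] J. Nilsson, $U(\mathfrak h)$-free modules and coherent families, *J. Pure Appl. Algebra* 220 (2016), 1475–1488.

[Sa] A. Savage, Classification of irreducible quasifinite modules over map Virasoro algebras, *Transform. Groups* 17 (2012), 547–570.

[Su1] Y. Su, Classification of quasifinite modules over the Lie algebras of Weyl type, *Adv. Math.* 174 (2003), 57–68.

[Su2] Y. Su, Quasifinite representations of a Lie algebra of Block type, *J. Algebra* 276 (2004), 117–128.

[Z] E. Zelmanov, Idempotents in conformal algebras, in *Proceedings of the Third International Algebra Conference*, Kluwer, 2003, 257–266.
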